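# Positive mass for GJMS operators: a proof below order four and a counterexample at order six

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the positive mass theorem, with rigidity, for the fractional GJMS operators $P_{2\gamma}$ of a Poincaré–Einstein manifold when $\gamma\in(0,1)\cup(1,2)$. For $\gamma<1$ this is the positive mass conjecture of Kim, Musso and Wei. The theorem follows from a sharp global lower bound for the Green's function, which we show fails for every $\gamma\in(2,3)$. We also show that the positive mass theorem is false for the sixth-order GJMS operator, even when the operator, its Green's function, the Ricci curvature and the $Q$-curvatures of orders four and six are all positive.

## 1. Introduction

Case and Luo [CL] realize the fractional GJMS operators $P_1,P_3,P_5$ as Dirichlet-to-Neumann maps of the sixth-order GJMS operator. They deduce sharp trace inequalities on the model spaces, with a view to the higher-order fractional Yamabe problem. In the classical Yamabe problem, the step from the model to a general manifold is the positive mass theorem. We determine how far that theorem extends.

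Let $(X^{n+1},g)$, $n\ge2$, be a connected Poincaré–Einstein manifold, $\mathrm{Ric}_g=-ng$, with conformal infinity $(M,[h])$. As in [CC, NSS], the compactification is assumed smooth. Each $h\in[h]$ determines a collar $\{r\le r_0\}$ on which $g=r^{-2}(dr^2+h_r)$. For $0<\gamma<n/2$ put
$$\zeta=\tfrac n2-\gamma,\qquad s=\tfrac n2+\gamma,\qquad a_\gamma=4^\gamma\pi^{n/2}\,\Gamma(\gamma)/\Gamma(\zeta).$$
Let $P=P_{2\gamma}$ be the Graham–Zworski operator and $Q_{2\gamma}=\zeta^{-1}P1$. If $P$ is invertible, define its Green's function by $PG_p=a_\gamma\delta_p$. Then $G_p(x)\sim|x|^{-2\zeta}$, where $|x|=d_h(x,p)$.

Call $h$ *normalized at $p$* in either of the following cases:

- $h$ is flat near $p$;
- $3\le n<2\gamma+4$, and the Schouten tensor $A$ and the symmetrization of $\nabla A$ vanish at $p$. Conformal normal coordinates [LP] achieve this.

The *mass* is then
$$m(p)=\liminf_{x\to p}\big(G_p(x)-|x|^{-2\zeta}\big).$$
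It is the constant term of $G_p$ whenever $G_p$ has an expansion to that order.

### Previous results

**Orders below two.** Kim, Musso and Wei [KMW, Conjecture 1.6] consider $\gamma\in(0,1)$, $\lambda_1(-\Delta_g)>n^2/4-\gamma^2$, positive fractional Yamabe constant, and $M$ locally conformally flat or $n=2$. They conjecture that $m\ge0$, with equality only for hyperbolic space.

Mayer and Ndiaye [MN1] obtained the expansion of $G_p$ but not the sign of $m$. The case $\gamma=1/2$ reduces to the classical positive mass theorem with boundary [ABL]. The general case is stated as open in [ALW]. The fractional Yamabe problem has been studied by methods that avoid the mass, using barycenters [MN2, NSS] or volume comparison [WZ].

**Orders between two and four.** Case and Chang [CC] proved that $P$ is positive and satisfies the maximum principle if some metric has nonnegative scalar curvature and $Q_{2\gamma}\ge0$, $Q_{2\gamma}\not\equiv0$. I know of no earlier positive mass theorem in this range.

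**Integer orders.** For the Paneitz operator the positive mass theorem is due to Humbert–Raulot [HR], Gursky–Malchiodi [GM] and Hang–Yang [HY]. From order six on, the mass was defined by Michel [Mi]. Its positivity is an assumption, additional to positivity of the Green's function, in the existence and compactness theorems of [MV, MP, Am]. Gong, Li and Wei [GLW] showed that the Green's function of $P_6$ can change sign on $S^2\times S^5$. This leaves open the sign of the mass when the Green's function is positive.

### New results

Define the *renormalized distance* $\mathfrak d$ on $M$ by
$$\mathfrak d(x,y)^2=\lim_{r,r'\to0}\ rr'\exp d_g\big((r,x),(r',y)\big).$$
The limit exists because, by the triangle inequality, the expression is nondecreasing in $r$ and $r'$. On the round sphere bounding hyperbolic space, $\mathfrak d$ is the chordal distance.

Our standing hypothesis is:

**(A)** $0<\gamma<\min\{2,n/2\}$ and $\gamma\neq1$. If $\gamma<1$, then $\lambda_1(-\Delta_g)>n^2/4-\gamma^2$. If $\gamma>1$, then $[h]$ contains a metric of positive scalar curvature.

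**Theorem 1.** *Assume (A), and suppose that some $h_0\in[h]$ has $Q_{2\gamma}\ge0$, $Q_{2\gamma}\not\equiv0$. Then $P$ is invertible, and the following hold for every $h\in[h]$ and $p\in M$.*

1. *There is a constant $c\ge0$, positive unless $(X,g)$ is hyperbolic space, such that*
$$G_p(x)\ge\mathfrak d(x,p)^{2\gamma-n}+c\qquad\text{for all }x\ne p.$$
2. *If $h$ is normalized at $p$, then $m(p)\ge0$, with equality if and only if $(X,g)$ is hyperbolic space.*
3. *If $\gamma>1$, then $h_0$ has nonnegative scalar curvature and $P$ is a positive operator.*

For $\gamma<1$, a positive fractional Yamabe constant gives a metric with $Q_{2\gamma}>0$ [GQ]. So part 2 proves the positivity and rigidity conjectured in [KMW]. By part 3, the scalar curvature of $h_0$ need not be assumed nonnegative in the maximum principle of [CC] or the existence theorem [NSS, Theorem 1.2]: a positive Yamabe constant suffices.

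The bound $\gamma<2$ in Theorem 1 cannot be raised. In particular, the theorem applies to $P_1$ and $P_3$ but not to $P_5$.

**Theorem 2.** *Let $2<\gamma<3$ and $n>2\gamma$. There is a Poincaré–Einstein manifold whose conformal infinity is a product $S^1\times S^{n-1}$ with positive scalar curvature and $Q_{2\gamma}>0$, on which some sign-changing function $f$ satisfies $P_{2\gamma}f>0$. Thus $P_{2\gamma}$ has no nonnegative Green's function.*

At order six, even a positive Green's function does not force positive mass.

**Theorem 3.** *Let $M^7=S^2\times S^5$, where the factors have sectional curvatures $17$ and $1$. Then $\mathrm{Ric}$, $Q_4$ and $Q_6$ are positive, $P_6$ is a positive operator, and its Green's function is everywhere positive. Nevertheless, at every point,*
$$G_p(x)=|x|^{-1}+m+o(1)\qquad\text{with }m<-0.07 .$$

The sign of this $m$ is conformally invariant. If $\hat h=e^{2\sigma}h$ and $\lambda=e^{(\sigma(x)+\sigma(p))/2}$, then $\hat G_p=G_p/\lambda$ and $d_{\hat h}=\lambda|x|(1+O(|x|^2))$. Hence $\hat m=e^{-\sigma(p)}m$.

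**Sources of ideas.** Transplanting a radial solution from hyperbolic space goes back to Cheeger and Yau, and was used in this setting in [WZ]. Using a power of the Green's function of the conformal Laplacian is the idea of [HR, HY]; Case and Chang suggested that it should give a fractional maximum principle. We implement it with Lee's eigenfunction [Le]. The Paneitz analogue of Theorem 1(3) is due to Li [Li]. The family $S^2\times S^5$ is the one used in [GLW], at a different ratio of radii.

## 2. Preliminaries

Sections 2–4 assume (A). If $\gamma>1$, then $\lambda_1(-\Delta_g)=n^2/4$ by [Le] and $M$ is connected by [WY]. So in all cases $\lambda_1(-\Delta_g)>\zeta s$. Put $D=-\Delta_g-\zeta s$ and $J=\operatorname{tr}A$. We use three standard facts.

**(F1)** [FG] We have $h_r=h+O(r^2)$, and $h_r=h+O(r^n)$ where $h$ is flat. For $n\ge3$,
$$h_r=h-r^2A+O(r^{\min(n,4)}),\qquad dv_{h_r}=\big(1-\tfrac12Jr^2+O(r^4)\big)dv_h.$$
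The sectional curvatures of $g$ tend to $-1$ at infinity, and its injectivity radius is bounded below.

**(F2)** [GZ] For $f\in C^\infty(M)$ there is a unique solution $u=\mathcal Pf$ of $Du=0$ with $r^{-\zeta}u\to f$. It satisfies
$$u=r^\zeta\Big(f+\frac{r^2}{4(\gamma-1)}(\Delta_hf-\zeta Jf)+r^{2\gamma}Sf+o(r^{2\gamma})\Big).$$
The $r^2$ term is omitted when $\gamma<1$, and the expansion may be differentiated by $r\partial_r$.

By definition $P=d_\gamma S$, where $d_\gamma=4^\gamma\Gamma(\gamma)/\Gamma(-\gamma)$. The constant $d_\gamma$ is positive on $(1,2)$ and negative on $(0,1)\cup(2,3)$. The operator $P$ is a self-adjoint, conformally covariant, classical pseudodifferential operator with principal symbol $|\xi|^{2\gamma}$. On the unit sphere, $P1=\Gamma(s)/\Gamma(\zeta)$.

If $n\ge3$ and $\lambda_1=n^2/4$, then $P_{2\gamma}f\to Lf$ uniformly as $\gamma\to1$, where $L=-\Delta_h+\frac{n-2}2J$.

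**(F3)** [Le] For $n\ge3$ there is a positive solution of $\Delta_gV=(n+1)V$ with
$$V=r^{-1}+\tfrac1{2n}Jr+O(r^3),$$
and the $g$-gradient of the remainder is also $O(r^3)$. Indeed, by (F1) the first two terms solve the equation up to $O(r^3)$. The operator $\Delta_g-(n+1)$ is invertible on Hölder spaces with weight $r^\delta$ for $-1<\delta<n+1$.

Let $\psi$ be a smooth function on $X$ equal to $r^s+r^{s+1}$ on the collar. Since $D\psi=-(2\gamma+1)r^{s+1}+O(r^{s+2})$, we may shrink $r_0$ so that $D\psi\le0$ on the collar.

**Lemma 4.**

(a) *If $DW\ge0$ and $\liminf_{r\to0}r^{-\zeta}W\ge0$, then $W\ge0$. Moreover, $W\ge\psi(r_0)^{-1}\big(\min_{r=r_0}W\big)\,r^s$ on the collar.*

(b) *For each compact $Z\subset X$ there is $c>0$ such that $\mathcal Pf\ge c\int_Mf$ on $Z$ for all $f\ge0$.*

*Proof.* (a) The negative part of $W+\varepsilon\mathcal P1$ has compact support. Testing the differential inequality against it and using $\lambda_1>\zeta s$ shows that it vanishes. Let $\varepsilon\to0$. For the second claim, apply the same argument on the collar to $W-\psi(r_0)^{-1}(\min_{r=r_0}W)\psi$.

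(b) By (a), $u=\mathcal Pf\ge0$. Green's formula gives $\int_Xu\,D\psi=2\gamma\int_Mf$. Since $D\psi\le0$ on the collar, $\int_Mf\le C\int_{X\setminus\{r<r_0\}}u$. Now apply Harnack's inequality. ∎

**Lemma 5.** *If a smooth function $\beta$ on $X$ satisfies $|\nabla\beta|=1$ and $\Delta\beta=n$, then $X$ is hyperbolic space.*

*Proof.* Bochner's formula gives $|\nabla^2\beta|^2=n$. The Hessian annihilates $\nabla\beta$ and has trace $n$, so $\nabla^2\beta=g-d\beta^2$. Hence $X=\mathbb R\times N$ and $g=dt^2+e^{2t}g_N$, with $g_N$ complete.

Planes tangent to $N$ have curvature $-1+e^{-2t}K_N$. The curvature of $g$ is bounded, so letting $t\to-\infty$ shows that $N$ is flat. A noncontractible loop in $N$ would give arbitrarily short noncontractible loops in $X$, contrary to (F1). So $N=\mathbb R^n$. ∎

For $o\in X$ write $\rho_o=d_g(o,\cdot)$.

**Lemma 6.**

(a) *For fixed $o$ there is a continuous function $b_o$ on $M$ such that $\rho_o=-\log r+b_o+O(r^2)$. Also $r\partial_r\rho_o=-1+O(r^2)$ almost everywhere.*

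(b) *Let $o=(\varepsilon,p)$, $\omega_\varepsilon=\varepsilon e^{b_o}$ and $\delta^2=\min\{\varepsilon^2+|x|^2,r_0^2\}$. Then $\omega_\varepsilon\downarrow\mathfrak d(\cdot,p)^2$ as $\varepsilon\downarrow0$, and*
$$\omega_\varepsilon(x)\ge(1-C\delta^2)\delta^2.$$
*Here $C$ is independent of $\varepsilon$, and we may assume $Cr_0^2\le1/2$.*

(c) *If $h$ is normalized at $p$, then $\mathfrak d(x,p)^{-2\zeta}\ge|x|^{-2\zeta}-o(1)$ as $x\to p$.*

*Proof.* (a) Along a unit speed geodesic in the collar, let $\sigma$ be the length of the component of the velocity tangent to the level sets of $r$. Since $\partial_rh_r=O(r)$, the geodesic equations give
$$(\log r)''=-(1+O(r^2))\sigma^2\le0,\qquad(\sigma/r)'=O(r)\,r'\,\sigma/r.$$
Choose a small $r_1$ with $o\notin\{r\le r_1\}$. Consider a minimizing geodesic from $o$ to a point of $\{r<r_1\}$. After its last crossing of $\{r=r_1\}$, the function $r$ decreases along it, so $\sigma/r\le C/r_1$ there.

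Where $\rho_o$ is differentiable, its gradient is the terminal velocity of such a geodesic. Thus $r\partial_r\rho_o=-\sqrt{1-\sigma^2}=-1+O(r^2)$. Integrating in $r$ gives the expansion.

(b) The monotone convergence follows from the definition of $\mathfrak d$. Consider a curve from $(\varepsilon,p)$ to $(r,x)$, with $r$ small. If it leaves the collar of height $\delta$, its length is at least $\log(\delta^2/\varepsilon r)$.

Otherwise put $\lambda^2=1-C\delta^2$. The map $(r,y)\mapsto(r,\lambda|y|)$ to the hyperbolic half-plane does not increase the length of the curve. The distance $d$ between the images of the endpoints satisfies $r\varepsilon e^d\to\varepsilon^2+\lambda^2|x|^2$ as $r\to0$. Hence
$$\omega_\varepsilon(x)\ge\min\{\delta^2,\varepsilon^2+\lambda^2|x|^2\}\ge\lambda^2\delta^2.$$

(c) Let $\ell=|x|$, and let $c(t)$ be the unit speed $h$-geodesic from $p$ to $x$. Use the curve $(r(t),c(t))$ with $r(t)=\sqrt{t(\ell-t)}$, and set $e=h_{r(t)}(\dot c,\dot c)-1$. Since $1+\dot r^2=\ell^2/4r^2$, its length exceeds that of the hyperbolic semicircle by at most $\ell^{-1}\int_0^\ell|e|\,dt$. Therefore $\mathfrak d(x,p)^2\le\ell^2\exp(\sup|e|)$.

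By (F1), $e=O(\ell^n)$ in the flat case. In the other case $A(\dot c,\dot c)=O(t^2)$, so $e=O(\ell^{\min(n,4)})$. In both cases $e=o(\ell^{2\zeta})$. ∎

## 3. The key inequality

For $\gamma<1$, put $H_p=\mathfrak d(\cdot,p)^{-2\zeta}$.

For $\gamma>1$, let $K_p>0$ be the Green's function of the conformal Laplacian, $LK_p=a_1\delta_p$, and put
$$H_p=K_p^{\theta},\qquad\theta=\frac{2\zeta}{n-2}\in(0,1).$$
In both cases $H_p$ is positive and integrable.

**Proposition 7.** *Assume (A). For each $p$ there is $c_p\ge0$, positive unless $X$ is hyperbolic space, such that*
$$\int_MH_p\,Pf+c_p\int_Mf\le a_\gamma f(p)\qquad\text{for all }0\le f\in C^\infty(M).\tag{1}$$

### Proof for $0<\gamma<1$

Let $\phi(t)$ be the radial solution of $D\phi=0$ on hyperbolic space with $\phi\sim e^{-\zeta t}$. It is positive by Lemma 4. Also $\phi'<0$, because $(\sinh^nt\,\phi')'=-\zeta s\sinh^nt\,\phi$. By (F2) with $r=2e^{-t}$,
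$$\phi(t)=e^{-\zeta t}-\kappa e^{-st}+o(e^{-st}),\qquad\kappa=\frac{4^\gamma\,\Gamma(s)}{|d_\gamma|\,\Gamma(\zeta)}.$$

By the Laplacian comparison theorem, $\nu_o=n\coth\rho_o-\Delta\rho_o$ is a nonnegative Radon measure on $X$. The locally Lipschitz function $U=\phi(\rho_o)$ satisfies $DU=\phi'(\rho_o)\nu_o$.

Let $u=\mathcal Pf\ge0$. Let $\chi(r)$ increase from $0$ at $r=\delta$ to $1$ at $r=2\delta$, and extend it by constants. Then
$$\int_X\chi u\,\phi'(\rho_o)\,d\nu_o=\int_X\langle\nabla\chi,u\nabla U-U\nabla u\rangle=\iint\chi'(r)\,r^{-n}\big(u\,r\partial_rU-U\,r\partial_ru\big)\,dv_{h_r}\,dr .$$

Since $2\gamma<2$, Lemma 6(a) gives
$$U=r^\zeta e^{-\zeta b_o}-\kappa r^se^{-sb_o}+o(r^s),$$
together with the corresponding expansion of $r\partial_rU$. Hence
$$r^{-n}\big(u\,r\partial_rU-U\,r\partial_ru\big)=-2\gamma\big(\kappa fe^{-sb_o}+e^{-\zeta b_o}Sf\big)+o(1).$$
Letting $\delta\to0$, we obtain the identity
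$$\int_Me^{-\zeta b_o}Pf+\frac{|d_\gamma|}{2\gamma}\int_Xu\,|\phi'(\rho_o)|\,d\nu_o=\frac{4^\gamma\Gamma(s)}{\Gamma(\zeta)}\int_Mfe^{-sb_o}.\tag{2}$$

Take $o=(\varepsilon,p)$, multiply (2) by $\varepsilon^{-\zeta}$, and let $\varepsilon\to0$. The first term becomes $\int\omega_\varepsilon^{-\zeta}Pf$, which tends to $\int H_pPf$. On the right, Lemma 6(b) gives
$$\limsup_{\varepsilon\to0}\int_Mf\,\varepsilon^{2\gamma}\omega_\varepsilon^{-s}\le f(p)\int_{\mathbb R^n}\frac{dy}{(1+|y|^2)^{s}}=\frac{\pi^{n/2}\Gamma(\gamma)}{\Gamma(s)}f(p).$$
So the right side has upper limit at most $a_\gamma f(p)$. Dropping the middle term proves (1) with $c_p=0$.

Now keep the middle term. The functions $\rho_o+\log\varepsilon$ are 1-Lipschitz, locally bounded below, and decrease as $\varepsilon\downarrow0$. They converge locally uniformly to a Busemann function $\beta$. Consequently $\nu_o\to\nu:=n-\Delta\beta$ against compactly supported continuous functions, and $\varepsilon^{-\zeta}|\phi'(\rho_o)|\to\zeta e^{-\zeta\beta}$ locally uniformly.

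If $\nu\ne0$, Lemma 4(b) shows that the middle term has lower limit at least $c_p\int f$, with $c_p>0$ independent of $f$.

If $\nu=0$, then $\beta$ is smooth and $\Delta\beta=n$. Being a limit of shifted distance functions, it satisfies $\min_{\partial B_t(z)}\beta=\beta(z)-t$, so $|\nabla\beta|=1$. By Lemma 5, $X$ is hyperbolic space. ∎

### Proof for $1<\gamma<2$

The statement is conformally covariant, up to multiplying $c_p$ by a positive constant. So assume $J_h>0$, and write $K=K_p$.

**Step 1: approximation.** Choose a smooth, concave, nondecreasing function $\tau$ with $\tau(t)=t$ for $t\le1$ and $\tau$ constant for $t\ge3$. Set $w_j=j\,\tau(K/j)$. These functions are smooth and increase to $K$. With $\tau$ and its derivatives evaluated at $K/j$,
$$Lw_j=-j^{-1}\tau''\,|\nabla K|^2+\tfrac{n-2}2J\,(j\tau-\tau'K)\ge0 .$$
So $h_j=w_j^{4/(n-2)}h$ has $J_j\ge0$, and $J_j=0$ on $\{K<j\}$. The functions $f_j=w_j^\theta$ converge to $H_p$ in $L^1$.

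**Step 2: a supersolution.** Let $r_j$ be the geodesic defining function of $h_j$, and let $V_j$ be the function given by (F3) for $h_j$. Put $T_j=V_j^2-|\nabla V_j|^2$. Bochner's formula gives
$$\Delta T_j=-2|\nabla^2V_j-V_jg|^2\le0 .$$
By (F3), $T_j$ has boundary value $2J_j/n\ge0$. Hence $T_j\ge0$.

The function $W_j=V_j^{-\zeta}-\mathcal Pf_j$ satisfies $r^{-\zeta}W_j\to0$ and
$$DW_j=\zeta(\zeta+1)\,T_j\,V_j^{-\zeta-2}\ge0.\tag{3}$$
So Lemma 4(a) applies to $W_j$.

Now work over $\{K<j\}$. There $V_j^{-\zeta}=r_j^\zeta(1+O(r_j^4))$. The function $\mathcal Pf_j$ is the Poisson extension of $1$ with respect to $h_j$, and its $r_j^2$ term vanishes since $J_j=0$. Because $2\gamma<4$, (F2) and conformal covariance give
$$W_j=-r^sSf_j+o(r^s).$$
Since $d_\gamma>0$, Lemma 4(a) yields
$$Pf_j\le-c_j\quad\text{on }\{K<j\},\qquad c_j=d_\gamma\,\psi(r_0)^{-1}\min_{r=r_0}W_j\ge0.\tag{4}$$

**Step 3: the limit.** Choose a smooth $\eta\ge0$, $\eta\not\equiv0$, with $\eta\le K^{-2/(n-2)}$. Taking the difference of two solutions from (F3) gives a solution $V_*$ of $\Delta V_*=(n+1)V_*$ with $rV_*\to\eta$. Since $rV_j\to w_j^{-2/(n-2)}$, the maximum principle gives $0<V_*\le V_j\le V_1$. Also $0\le\mathcal Pf_j\le V_j^{-\zeta}$.

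By elliptic estimates, along a subsequence, $V_j\to V>0$, $T_j\to T\ge0$ and $W_j\to W\ge0$ locally smoothly. The limits satisfy (3). Put $c_p=\lim c_j$.

If $c_p=0$, the nonnegative superharmonic function $W$ has an interior zero, so $W\equiv0$. Then $T\equiv0$ by (3). The function $\beta=\log V$ satisfies the hypotheses of Lemma 5, so $X$ is hyperbolic space.

By (4) and self-adjointness, (1) holds for every $f\ge0$ that vanishes near $p$.

**Step 4: the pole.** Let $\chi_\varepsilon(x)=\chi(x/\varepsilon)$ in normal coordinates, where $0\le\chi\le1$ is a cutoff equal to $1$ near $0$. Since $P$ is classical with principal symbol $|\xi|^{2\gamma}$,
$$|P(\chi_\varepsilon f)|\le C\varepsilon^n(\varepsilon+|x|)^{-n-2\gamma},\qquad\varepsilon^{2\gamma}P(\chi_\varepsilon f)(\varepsilon y)\to f(p)\,(-\Delta)^\gamma\chi(y).$$
Also $H_p=(1+o(1))|x|^{-2\zeta}$ near $p$. Dominated convergence gives
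$$\int_MH_p\,P(\chi_\varepsilon f)\to f(p)\int_{\mathbb R^n}|y|^{-2\zeta}(-\Delta)^\gamma\chi\,dy=a_\gamma f(p).$$
Apply Step 3 to $(1-\chi_\varepsilon)f$ and let $\varepsilon\to0$. This proves (1). ∎

## 4. Proof of Theorem 1

First work with $h_0$, so that $q=P1\ge0$ and $q\not\equiv0$. We claim that for smooth $f$,
$$\int_MH_p\,Pf\ge0\ \text{ for all }p\quad\Longrightarrow\quad f\ge0.\tag{5}$$
Suppose instead that $\min f=f(p)=-t<0$. Then (1), applied to $f+t$, gives the contradiction
$$0\ge\int H_pPf+t\int H_pq>0 .$$

By (5), $P$ is injective. It is elliptic and self-adjoint, hence invertible. Again by (5), $P^{-1}$ preserves nonnegativity. These properties are conformally invariant.

**Part 1.** Let $h$ be arbitrary. Applying (1) to $f=P^{-1}\eta$, for all smooth $\eta\ge0$, gives
$$G_p\ge H_p+c_pP^{-1}1$$
almost everywhere. This holds everywhere off $p$, because $H_p$ is lower semicontinuous and $G_p$ is continuous there. Moreover $P^{-1}1>0$, since
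$$a_\gamma(P^{-1}1)(y)=\int G_y\ge\int H_y>0.$$
This proves part 1 for $\gamma<1$.

For $\gamma>1$ it remains to show $H_p\ge\mathfrak d(\cdot,p)^{-2\zeta}$. Here $\lambda_1=n^2/4$, so (1) holds for every order $2\gamma'<2$. Letting $\gamma'\uparrow1$ gives
$$\int\mathfrak d(\cdot,p)^{2-n}Lf\le a_1f(p)\qquad\text{for }f\ge0.$$
Taking $f=L^{-1}\eta$ gives $K_p\ge\mathfrak d(\cdot,p)^{2-n}$. Raise this to the power $\theta$.

**Part 2.** Part 1 and Lemma 6(c) give $m(p)\ge c$. It remains to check that $m(p)=0$ on hyperbolic space.

In that case, choose stereographic coordinates $y$ centered at $p$ in which $h=e^{2\sigma}|dy|^2$, $\sigma(0)=0$ and $d\sigma(0)=0$. Then $G_p=e^{-\zeta\sigma}|y|^{-2\zeta}$. For $n\geq3$ the normalization forces $\sigma=0$ near $0$ in the flat case, and $\sigma=O(|y|^4)$ in the other case. For $n=2$ we have $\sigma=O(|y|^2)$. In all cases $\sigma=o(|y|^{2\zeta})$, so $m(p)=0$.

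**Part 3.** Return to $h_0$. Away from $p$,
$$(-\Delta+\zeta J)H_p=\theta(1-\theta)K_p^{\theta-2}|\nabla K_p|^2\ge0.$$
Since $2\zeta<n-2$, there is no contribution at $p$, so this holds in distributions on $M$.

For smooth $\eta\ge0$, let $f=P^{-1}(-\Delta+\zeta J)\eta$. Then $f\ge0$ by (5), and therefore
$$\zeta\int J\eta=\int Pf=\int fq\ge0.$$
Hence $J\ge0$. Case and Chang [CC] proved that $J\ge0$ and $Q_{2\gamma}\ge0$ imply $P\ge0$. Since $P$ is invertible, $P>0$. ∎

## 5. Proof of Theorem 2

Let $g_\kappa$ be the round metric of curvature $\kappa>0$ on $S^{n-1}$. Consider the AdS–Schwarzschild metric
$$g=F^{-1}dR^2+F\,d\tau^2+R^2g_\kappa,\qquad F=R^2+\kappa-(1+\kappa)R^{2-n},\qquad R\ge1,$$
where $\tau$ has period $4\pi/F'(1)$. It is Poincaré–Einstein, and its conformal infinity $d\tau^2+g_\kappa$ has positive scalar curvature.

Let $Y$ be an eigenfunction of $-\Delta_{g_\kappa}$ with eigenvalue $b$. Its Poisson extension is $u(R)Y$, where $u$ is regular at $R=1$ and
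$$R^{1-n}(R^{n-1}Fu')'=(bR^{-2}-\zeta s)u,$$
$$R^\zeta u=1+c_2R^{-2}+c_4R^{-4}+S(\kappa,b)R^{-2\gamma}+o(R^{-2\gamma}).$$
Both $F/R^2$ and $rR$ are even in $1/R$ modulo $O(R^{-n})$, and $n>2\gamma$. So no logarithm occurs, even for $2\gamma=5$, and $P_{2\gamma}Y=d_\gamma S(\kappa,b)Y$.

The ODE also makes sense at $\kappa=0$. There $v=R^\zeta u$ satisfies
$$(\alpha v')'=\big(\zeta^2R^{-1-2\zeta}+bR^{2\gamma-3}\big)v,\qquad\alpha=R^{2\gamma+1}(1-R^{-n}).$$
For $b=0$ the regular solution is positive and increasing, so it can be normalized to tend to $1$. The Frobenius solutions at $1$ and $\infty$ depend analytically on the parameters. Hence $S$ is analytic near $(0,0)$. Integrating the equation gives
$$-2\gamma S(0,0)=\zeta^2\int_1^\infty R^{-1-2\zeta}v\,dR>0.$$

At $\kappa=0$ we have $c_2=-b/(4(\gamma-1))$ and $c_4=O(b^2)$. Let $\dot v=\partial_bv|_{b=0}$ and $w=\alpha(v\dot v'-\dot vv')$. The expansion gives
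$$w=\frac{R^{2\gamma-2}}{2\gamma-2}-2\gamma\,\partial_bS(0,0)+o(1).$$
On the other hand, $w(1)=0$ and $w'=R^{2\gamma-3}v^2\le R^{2\gamma-3}$. So $w\le(R^{2\gamma-2}-1)/(2\gamma-2)$, which forces $\partial_bS(0,0)>0$.

Since $d_\gamma<0$, for small $\kappa>0$ the eigenvalues
$$\Lambda_0=d_\gamma S(\kappa,0),\qquad\Lambda_1=d_\gamma S(\kappa,(n-1)\kappa)$$
satisfy $0<\Lambda_1<\Lambda_0$. In particular $Q_{2\gamma}>0$.

We conclude as in [GLW]. Take a first spherical harmonic $Y$ with range $[-1,1]$, and choose $1<t<\Lambda_0/\Lambda_1$. Then $f=1+tY$ changes sign, while $P_{2\gamma}f=\Lambda_0+t\Lambda_1Y>0$. ∎

## 6. Proof of Theorem 3

On the two factors, the Schouten tensor has eigenvalues $5/2$ and $-1/10$, and the Bach tensor has eigenvalues $31.2$ and $-12.48$. Thus $J=9/2$ and $Q_4=\frac72J^2-2|A|^2>0$.

Products of spherical harmonics of degrees $\ell$ and $j$ have Laplace eigenvalues $a=17\ell(\ell+1)$ and $b=j(j+4)$ on the two factors. By the formula for $P_6$ in [CL], the corresponding eigenvalue of $P_6$ is exactly
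$$\Pi=(a+b)^3+(a+b)(35.35\,b-6.25\,a)+164.4875\,a+100.0075\,b+404.528125 .$$
This agrees with the spectrum in [GLW, §3], evaluated at curvature ratio $1/17$ and rescaled. Since $a=0$ or $a\ge34$, we have $\Pi>0$. Hence $P_6>0$ and $Q_6>0$.

We compare $P_6$ with $(-\Delta+12)^3$, whose eigenvalues are $\tilde\Pi=(a+b+12)^3$. Let $\mathcal G$ and $\tilde{\mathcal G}$ be $\operatorname{Vol}(M)$ times the kernels of the two inverses. By the maximum principle, $\tilde{\mathcal G}>0$. Put
$$N=j+2,\qquad m_j=\frac{N^4-N^2}{12},\qquad y=y_\ell=17(\ell+\tfrac12)^2,\qquad c_*=\frac{\pi}{32\sqrt{17}}=0.0238108\ldots$$

Let $z'$ and $z$ be the cosines of the angles on $S^2$ and $S^5$. Let $\mathsf L_\ell(z')$ and $Z_j(z)$ be the zonal harmonics normalized to equal $1$ at $1$. They are bounded by $1$ in absolute value. Then
$$\mathcal G=\tilde{\mathcal G}+\sum_{\ell\ge0}e_\ell(z)\,\mathsf L_\ell(z'),\qquad e_\ell=(2\ell+1)\sum_{j\ge0}m_j\Big(\frac1\Pi-\frac1{\tilde\Pi}\Big)Z_j.\tag{6}$$
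The double series converges absolutely and uniformly, because $1/\Pi-1/\tilde\Pi=O((1+a+b)^{-4})$ and $\dim M=7$. Define
$$c_\ell=\frac{2\ell+1}{c_*}\sum_j\frac{m_j}{\Pi},\qquad\tilde c_\ell=\frac{2\ell+1}{c_*}\sum_j\frac{m_j}{\tilde\Pi},$$
so that $e_\ell(1)=c_*(c_\ell-\tilde c_\ell)$.

### Step 1: a formula for the mass

We claim that
$$m=\sqrt{17}\,\sum_{\ell\ge0}(c_\ell-1).\tag{7}$$

We have $(-\Delta+12)^{-3}=\int_0^\infty\frac{t^2}2e^{-12t}e^{t\Delta}dt$ and $\operatorname{Vol}(M)=4\pi^4/17$. The heat kernel expansion and dominated convergence give
$$\tilde{\mathcal G}=\frac{\operatorname{Vol}(M)}{128\pi^3|x|}+\tilde m+o(1),\qquad\tilde m=\int_0^\infty\frac{t^2}2\Big(e^{-12t}\operatorname{Tr}e^{t\Delta}-\frac{\sqrt\pi}{32\cdot17}\,t^{-7/2}\Big)dt.$$
Inside the bracket, add and subtract
$$\Theta(t)=\frac{\sqrt\pi}{32}\,t^{-5/2}\sum_\ell(2\ell+1)e^{-ty_\ell}.$$
Each term of $\Theta$ has integral $c_*$ against $t^2dt/2$. The heat trace of $S^5$ is $\frac{\sqrt\pi}{32}t^{-5/2}(1+O(t))$ as $t\to0$. So $e^{-12t}\operatorname{Tr}e^{t\Delta}-\Theta$ can be integrated term by term in $\ell$, and contributes $c_*\sum(\tilde c_\ell-1)$.

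What remains is a multiple of
$$\int_0^\infty t^{-1/2}\Big(\sum_\ell(2\ell+1)e^{-t(\ell+1/2)^2}-\frac1t\Big)dt=2\,\Gamma(\tfrac12)\,\zeta_{\rm Hurwitz}(0,\tfrac12)=0 .$$
By (6), the constant term of $\mathcal G$ is therefore $c_*\sum(c_\ell-1)$. Since $a_3=128\pi^3$ and $a_3c_*/\operatorname{Vol}(M)=\sqrt{17}$, this proves (7).

### Step 2: for $\ell\ge1$, $e_\ell$ is nonnegative and nondecreasing

Put $\bar\mu=y+53/15$ and $\Lambda=N^2+\bar\mu$. Then
$$\Pi=\Lambda^3-\Sigma\Lambda+\Xi,\qquad\Sigma=41.6\,a+\tfrac{4748}{15},\qquad\Xi=\tfrac{1664}3a+2498.26\ldots$$
For $\ell\ge1$ we have
$$0<\Xi<14\Sigma,\qquad1730<\Sigma<41.6\,\bar\mu<\bar\mu^2.$$
Thus $27\Xi^2<4\Sigma^3$, and the cubic has three real roots, all less than $\sqrt\Sigma$. Hence $\Pi=\prod_{i=1}^3(N^2+\mu_i)$, where the $\mu_i$ are positive with mean $\bar\mu$.

Let $\mathbb E$ denote the average over $\mu=\sum\tau_i\mu_i$, with $(\tau_i)$ uniform on the standard simplex. Feynman's formula gives
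$$\frac1{\prod_i(N^2+\mu_i)}=\mathbb E\,(N^2+\mu)^{-3}=\int_0^\infty\frac{t^2}2e^{-tN^2}\,\mathbb E\,e^{-t\mu}\,dt.\tag{8}$$
Now $\tilde\Pi=(N^2+y+15/4)^3$. By Jensen's inequality, $\mathbb Ee^{-t\mu}\ge e^{-t\bar\mu}\ge e^{-t(y+15/4)}$. So $e_\ell$ is a nonnegative superposition of heat kernels of $S^5$. These kernels are positive and increasing in $z$, which proves the claim.

### Step 3: the sums $c_\ell$ for $\ell\ge1$

The partial fraction expansion of $\coth$ gives
$$\sum_j\frac{m_j}{(N^2+\mu)^3}=\frac\pi{64}\varphi(\mu),\qquad\varphi(\mu)=\frac43\,\frac{d^2}{d\mu^2}\Big[(\mu^{3/2}+\mu^{1/2})\coth\pi\sqrt\mu\Big].$$
Expand $\coth\pi\sqrt\mu=1+2\sum_{k\ge1}e^{-2\pi k\sqrt\mu}$. For $\mu\ge8$, the exponential terms contribute between $0$ and $27(\mu^{1/2}+\mu^{-1/2})e^{-2\pi\sqrt\mu}$ to $\varphi$. Therefore
$$\mu^{-1/2}-\tfrac13\mu^{-3/2}\le\varphi(\mu)\le\mu^{-1/2}-0.333\,\mu^{-3/2}\qquad(\mu\ge8).\tag{9}$$
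Since $\tilde c_\ell=\sqrt y\,\varphi(y+15/4)$, this gives
$$\tilde c_0<0.699,\qquad\tilde c_\ell\ge1-2.21/y_\ell .\tag{10}$$

**The case $\ell=1$.** Here $\Pi=b^3+137.35\,b^2+4557.4075\,b+38076.10\ldots$. Comparing coefficients in $b$ shows that $\Pi\ge\prod(N^2+x_i^2)$ with $(x_i)=(2.98,\,5.28,\,9.41)$. For $\mu_i=x_i^2$, the averages in (8) are
$$\mathbb E\mu^{-1/2}=\frac{8\sum_{i<k}x_ix_k}{3\prod_{i<k}(x_i+x_k)},\qquad\mathbb E\mu^{-3/2}=\frac8{\prod_{i<k}(x_i+x_k)}.$$
So (9) gives
$$c_1\le\sqrt{38.25}\cdot\frac83\cdot\frac{93.461-0.999}{1503.39}<1.015.\tag{11}$$

**The case $\ell\ge2$.** Put $\eta=\Sigma/\bar\mu^2$, so that $\eta<41.6/\bar\mu<0.38$. We have
$$\frac1\Pi\le\frac1{\Lambda(\Lambda^2-\Sigma)}=\int_{-1}^1\frac{(1-|\xi|)\,d\xi}{(\Lambda+\sqrt\Sigma\,\xi)^{3}},$$
and $\bar\mu-\sqrt\Sigma>8$. The binomial series gives
$$\int_{-1}^1\frac{(1-|\xi|)\,d\xi}{(1+\sqrt\eta\,\xi)^{1/2}}\le1+\frac\eta{16}+\frac7{384}\,\frac{\eta^2}{1-\eta}\le1+\frac{3.07}{\bar\mu}.$$
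Apply (9), using Jensen's inequality for the $\mu^{-3/2}$ term. Since $\sqrt{y/\bar\mu}\le1-1.766/\bar\mu$, we obtain
$$c_\ell\le\Big(1-\frac{1.766}{\bar\mu}\Big)\Big(1+\frac{3.07-0.333}{\bar\mu}\Big)\le1+\frac1{y_\ell}.\tag{12}$$
We also record that
$$\sum_{\ell\ge2}\frac1{y_\ell}=\frac1{17}\Big(\frac{\pi^2}2-\frac{40}9\Big)<0.02885 .$$

### Step 4: the term $\ell=0$

Write $10^6e_0=\sum w_jZ_j$. All $w_j$ are positive, since for $a=0$
$$0<\tilde\Pi-\Pi=0.65\,b^2+331.9925\,b+1323.471875\le0.65N^4+332N^2 .$$
Direct evaluation gives, to within $0.1$:

| $j$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|---|---|
| $w_j$ | 1893.3 | 1914.7 | 927.7 | 436.5 | 214.2 | 111.0 | 60.7 | 34.9 |

Since $\Pi,\tilde\Pi\ge N^6$, convexity gives
$$\sum_{j\ge8}w_j\le\frac{10^6}{12}\int_{9.5}^\infty\big(0.65N^{-4}+332N^{-6}\big)dN<93.$$
Hence $\sum_{j\ge5}w_j<300$ and $10^6e_0(1)<5690$. Together with (10), this gives
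$$c_0<0.938.\tag{13}$$

The first zonal harmonics are
$$Z_1=z,\qquad Z_2=\frac{6z^2-1}5,\qquad Z_3=\frac{8z^3-3z}5,\qquad Z_4=\frac{80z^4-48z^2+3}{35}.$$
Inserting these, and bounding the terms with $j\ge5$ by $300$, we get
$$10^6e_0(z)\ge E(z):=1420+1653z+819z^2+698z^3+490z^4 .$$
The polynomial $E$ is increasing on $[-1,1]$, since $E'=(1653+1638z)+z^2(2094+1960z)$.

### Step 5: the mass is negative

By (7), (11), (12) and (13),
$$m<\sqrt{17}\,(-0.062+0.015+0.029)<-0.07 .$$

### Step 6: the Green's function is positive

Let $\mathcal R=-10^6\sum_{\ell\ge1}e_\ell(z)\mathsf L_\ell(z')$. By (6), it suffices to show $\mathcal R<E(z)$. We bound $\mathcal R$ in two ways.

First, $0\le e_\ell\le e_\ell(1)$ by Step 2, and the Legendre polynomials $\mathsf L_2,\mathsf L_4$ are at least $-1/2$. So (10)–(12) give, everywhere,
$$\mathcal R\le10^6c_*\Big[0.0728+3.21\Big(0.02885-\frac1{2y_2}-\frac1{2y_4}\Big)\Big]<3470 .$$

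Second, $\mathcal R\le e:=10^6\sum_{\ell\ge1}e_\ell$. The mean of $e$ over $S^5$ is its $j=0$ coefficient. For $\ell\ge2$ and $b=0$ we have $\Pi\ge0.93a^3$, and $\sum_{\ell\ge2}(2\ell+1)(\ell(\ell+1))^{-3}\le1/24$. So the mean is at most
$$10^6\Big[3\Big(\frac1{38076}-\frac1{46^3}\Big)+\frac1{0.93\cdot17^3\cdot24}\Big]<58 .$$
The caps $\{z\ge0\}$, $\{z\ge1/2\}$ and $\{z\ge3/4\}$ have normalized volumes $1/2$, $0.1265\ldots>1/8$ and $0.0260\ldots>1/40$. Since $e$ is nonnegative and nondecreasing,
$$e(0)\le116,\qquad e(1/2)\le464,\qquad e(3/4)\le2320 .$$

Combining these bounds gives:

| range of $z$ | lower bound for $E$ | upper bound for $\mathcal R$ |
|---|---|---|
| $[-1,0]$ | 378 | 116 |
| $[0,1/2]$ | 1420 | 464 |
| $[1/2,3/4]$ | 2569 | 2320 |
| $[3/4,1]$ | 3569 | 3470 |

Hence $\mathcal G>\tilde{\mathcal G}>0$. This completes the proof of Theorem 3. ∎
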